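\documentclass[10pt,a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}

\title{The modified Lax--Phillips conjecture for convex obstacles of Gevrey and lower regularity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[lemma]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\un}{\mathrm{u}}
\newcommand{\st}{\mathrm{s}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\arsinh}{arsinh}

\begin{document}

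\maketitle

\begin{abstract}
We prove the modified Lax--Phillips conjecture for the Dirichlet Laplacian outside strictly convex Gevrey obstacles satisfying the no-eclipse condition, as predicted by Chaubet and Petkov. The proof allows the derivatives of order $k$ of the boundary to be as large as $e^{o(k^2)}$. For every large $r$, it gives $r^{1-\epsilon}$ resonances of modulus at most $r$ in a fixed strip. We adapt J\'ez\'equel's method for bounding dynamical determinants through open hyperbolic maps \cite{Jez26}.
\end{abstract}

\section{Introduction}

Let $n \geq 2$ and $J \geq 3$. Let $D \subseteq \R^n$ be the union of disjoint compact convex bodies $D_1,\dots,D_J$ whose boundaries are $C^\infty$ and have positive definite second fundamental form. We always assume Ikawa's \emph{no-eclipse condition}:
\begin{equation}\label{eq:eclipse}
D_k \cap \textup{convex hull}(D_i \cup D_j) = \emptyset \quad \textup{for } k \notin \{i,j\}.
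\end{equation}
The resolvent $(-\Delta-\mu^2)^{-1}$ of the Dirichlet Laplacian in $\R^n \setminus D$ is holomorphic for $\im \mu < 0$. After truncation it continues meromorphically to $\C$ if $n$ is odd, and to the logarithmic cover of $\C \setminus \{0\}$ if $n$ is even. Its poles are the \emph{resonances}. We count those in a strip, with multiplicity:
\begin{equation*}
N_\alpha(r) = \#\{\mu \textup{ resonance} : 0 < \arg \mu < \pi,\ \im \mu \leq \alpha,\ |\mu| \leq r\}.
\end{equation*}

Lax and Phillips \cite{LP} conjectured that trapped rays force resonances to approach the real axis. Ikawa \cite{Ika83} showed that this fails for two convex bodies. He then proposed the \emph{modified Lax--Phillips conjecture} \cite{Ika90a}: some strip contains infinitely many resonances, that is, $N_\alpha$ is unbounded for some $\alpha$. For the obstacles considered here, he related this question to the series
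\begin{equation}\label{eq:eta}
\eta(z) = \sum_{\gamma} (-1)^{m_\gamma} \frac{T_\gamma^{\#} e^{-zT_\gamma}}{|\det(I-\mathcal{P}_\gamma)|^{1/2}}, \qquad \re z \gg 1.
\end{equation}
The sum is over oriented periodic billiard rays, including iterates. We write $m_\gamma$ for the number of reflections, $T_\gamma$ for the length, $T_\gamma^\#$ for the primitive length and $\mathcal{P}_\gamma$ for the linearized Poincar\'e map. The conjecture holds for $D$ as soon as $\eta$ does not extend to an entire function. This is due to Ikawa \cite{Ika90a}; see \cite[Appendix B]{CP} for even $n$.

For the Neumann problem the sign $(-1)^{m_\gamma}$ is absent, and Landau's theorem provides a singularity. For the Dirichlet problem, rays of opposite parities and almost equal lengths might cancel each other. It is conjectured that $\eta$ is nevertheless never entire. This was proved for small balls by Ikawa \cite{Ika90b} and for small convex bodies by Stoyanov \cite{Sto09}. Chaubet and Petkov \cite{CP} showed that $\eta = \zeta'/\zeta$ for a function $\zeta$ meromorphic on $\C$, and proved the conjecture when $\partial D$ is real-analytic. To our knowledge these are the only known cases, apart from criteria that assume some separation of the lengths \cite{Pet25,Pet26}. In \cite[\S 1]{CP}, it is predicted that $\zeta$ has finite order and that the modified Lax--Phillips conjecture holds when $\partial D$ is Gevrey. We prove both statements.

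\begin{theorem}\label{thm:resonances_simple}
Assume that $\partial D$ is $s$-Gevrey for some $s \geq 1$. For every $\epsilon > 0$ there is $\alpha > 0$ such that $N_\alpha(r) \geq r^{1-\epsilon}$ for all large $r$. In particular, the modified Lax--Phillips conjecture holds for $D$.
\end{theorem}

\begin{theorem}\label{thm:zeta_simple}
Assume that $\partial D$ is $s$-Gevrey for some $s \geq 1$. Then $\zeta$ is a quotient of entire functions of finite order, and $\eta$ has a pole.
\end{theorem}

For analytic obstacles, \cite[Theorem 3]{CP} gives the bound of Theorem~\ref{thm:resonances_simple} along some sequence of radii. A bound for all large radii was known for the Neumann problem in odd dimension \cite{Pet02}.

Both theorems follow from the more general results of \S\ref{sub:results}, which concern all smooth obstacles. We show there that if $\eta$ is entire, then for \emph{every} large $k$ the boundary has a derivative of some order $j \leq k$ and of size at least $e^{cjk}$ (Theorem~\ref{thm:poles}). Hence $\eta$ has a pole, and the conclusion of Theorem~\ref{thm:resonances_simple} holds, whenever the derivatives of order $k$ are bounded by $e^{o(k^2)}$. Gevrey regularity corresponds to $e^{\mathcal{O}(k\log k)}$.

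\begin{remark}
We do not prove the conjecture for every $C^\infty$ obstacle. Determinants of smooth hyperbolic systems can have infinite order \cite{Jez20}, so we do not expect a growth estimate to be enough for that. Our estimate does show that, for arbitrary smooth shapes, the conjecture becomes true after a small translation of one obstacle, unless the length of the translation lies in a set of Hausdorff dimension zero (Theorem~\ref{thm:translation}).
\end{remark}

\subsection*{Strategy of proof}

The argument of Chaubet and Petkov is the following. If $\eta$ is entire, then $\zeta$ has neither zeros nor poles. For analytic obstacles, $\zeta$ has finite order by a theorem of Fried \cite{Fri95}. Thus $\eta$ is a polynomial, which is absurd. We replace Fried's theorem by a bound on $\zeta$ in the half-plane $\re z \geq -A$. This bound is valid for all smooth obstacles and is explicit in terms of $\mathcal{O}(A)$ derivatives of the boundary. If $\eta$ is entire, it yields an upper bound for the contribution of the shortest rays to \eqref{eq:eta}. These rays have two reflections, so they cannot cancel, and we obtain a lower bound on the derivatives.

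The bound on $\zeta$ comes from the main idea of \cite{Jez26}, which builds on work of Rugh \cite{Rug96} and Fried \cite{Fri95}. One removes the direction of the flow and works with open hyperbolic maps between transversals. The variable $z$ then enters the transfer operator only through a factor $e^{-z\tau}$. The determinant is estimated from the matrix of this operator in a Fourier basis, weighted by an escape function. This suits billiards well: the flow is discontinuous at reflections, but near the trapped set the billiard map is as regular as the boundary.

Two other ingredients are borrowed. The square root in \eqref{eq:eta} is produced by a lift to a Grassmann bundle, as in \cite{CV93,FT17,CP}. Also, in order to use finitely many derivatives, we take a logarithmic escape function. The transfer operator is then no longer trace class, and we split off a triangular part in the manner of Baladi and Tsujii \cite{BT08}. The Gevrey case alone could presumably be reached by building a Gevrey model of the billiard flow and quoting the bound of \cite{Jez26}, but this would not give Theorems~\ref{thm:growth} and~\ref{thm:poles}. A regularity condition close to ours, with $e^{\mathcal{O}(k^\upsilon)}$ and $\upsilon<2$ in place of $e^{o(k^2)}$, appears in the trace formula for Anosov flows of \cite{Jez21}.

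\subsection*{Structure of the paper}

Background and detailed statements are in \S\ref{sec:prelim}. In \S\ref{sec:reduction} we write $\zeta$ as a quotient of two determinants of an open hyperbolic map, and state the key estimate on them (Lemma~\ref{lem:key}). All the theorems are deduced from it by the end of \S\ref{sec:cancel}. The estimate is proved in \S\ref{sec:det}. Appendix~\ref{app} contains a lemma from complex analysis.

\section{Preliminaries}\label{sec:prelim}

\subsection{Billiard map and zeta function}

Let $\tau_0 = \min_{i \neq j} \dist(D_i,D_j)$. The support function $h_i(\omega) = \max_{x \in D_i} x \cdot \omega$ is smooth on $\R^n \setminus \{0\}$ and homogeneous of degree one. The map $\nabla h_i : S^{n-1} \to \partial D_i$ is the inverse of the Gauss map. Our phase space is the real-analytic manifold
\begin{equation*}
\mathcal{B} = \{(i,\omega,v) \in \{1,\dots,J\} \times S^{n-1} \times S^{n-1} : \omega \cdot v > 0\}.
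\end{equation*}
The point $(i,\omega,v)$ stands for the ray leaving $\nabla h_i(\omega)$ in the direction $v$. Let $\mathcal{B}_0$ be the open set of rays that meet $D$ again, the first intersection being transverse. The billiard map $B(i,\omega,v) = (j,\omega',v')$ and the flight time $\tau \geq \tau_0$ are defined on $\mathcal{B}_0$. They satisfy
\begin{equation}\label{eq:billiard}
\nabla h_j(\omega') = \nabla h_i(\omega) + \tau v, \qquad v' = v - 2 (v \cdot \omega')\omega'.
\end{equation}
Let $K$ be the set of points at which all positive and negative iterates of $B$ are defined. The following consequences of \eqref{eq:eclipse} are classical, see \cite{Ika88,Mor91,PS17} and \cite[\S 2 and Appendix A]{CP}.

\begin{proposition}\label{prop:billiard}
The map $B$ is a diffeomorphism onto its image and preserves a symplectic form. The set $K$ is compact and uniformly hyperbolic, with unstable and stable bundles $E_\un, E_\st$ of rank $n-1$. Recording the successive obstacles gives a homeomorphism from $K$ onto the set of sequences in $\{1,\dots,J\}^\Z$ whose consecutive terms are distinct.
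\end{proposition}

In particular, $K$ is totally disconnected and $B^m$ has at most $J^m$ fixed points. A periodic ray $\gamma$ with $m$ reflections corresponds to $mT_\gamma^\#/T_\gamma$ of these points. Writing $\tau_m = \sum_{j<m} \tau \circ B^j$ for $m \geq 1$, we therefore have $\eta = \zeta'/\zeta$ with
\begin{equation}\label{eq:zeta}
\zeta(z) = \exp\Big( - \sum_{m \geq 1} \frac{(-1)^m}{m} \sum_{B^m x = x} \frac{e^{-z\tau_m(x)}}{|\det(I - DB^m(x))|^{1/2}} \Big).
\end{equation}
The function $\eta$ is the Laplace transform of the measure
\begin{equation*}
\nu = \sum_\gamma (-1)^{m_\gamma} T_\gamma^\# |\det(I-\mathcal{P}_\gamma)|^{-1/2} \delta_{T_\gamma}.
\end{equation*}
Since $T_\gamma \geq m_\gamma \tau_0$, the number of rays of length at most $T$ grows at most exponentially. The determinants are bounded away from zero, so $\int e^{-\sigma t} \dd|\nu|(t) < \infty$ for large $\sigma$.

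\subsection{The wave trace}

Fix an even function $\varphi \in C^\infty(\R)$ supported in $[-1,1]$, such that $\varphi \geq 0$, $\hat\varphi \geq 0$ and $\varphi > 1$ on $[-1/2,1/2]$. Put
\begin{equation*}
\varphi_{T,\delta}(t) = \varphi\Big(\frac{t-T}{\delta}\Big), \qquad \Phi_{T,\delta}(z) = \int_\R e^{zt} \varphi_{T,\delta}(t) \dd t.
\end{equation*}
The function $\Phi_{T,\delta}$ decays rapidly in vertical strips. If $0 < \delta \leq T/2$ and $\re z \leq 0$, integration by parts gives, for every $p \geq 0$,
\begin{equation}\label{eq:PW}
|\Phi_{T,\delta}(z)| \leq C_p\, \delta\, e^{T \re z/2} (1+\delta|z|)^{-p}.
\end{equation}

Let $\Theta(t) = 2\tr(\cos(t\sqrt{-\Delta}) \oplus 0 - \cos(t\sqrt{-\Delta_0}))$ be the wave trace, where $\Delta_0$ is the Laplacian on $\R^n$. We need two known facts about this distribution. They are used only in the proof of Theorem~\ref{thm:resonances}.

\begin{proposition}\label{prop:wave}
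\begin{enumerate}[label=(\roman*)]
\item There is a set $\mathcal{R}$ of resonances with arguments in $(0,\pi)$, having $\mathcal{O}(r^n)$ elements of modulus at most $r$, such that $\Theta(t) - \sum_{\mu \in \mathcal{R}} e^{i\mu t}$ is a bounded function on $(1,+\infty)$. Resonances are repeated according to multiplicity.
\item There is $C > 0$ such that for $T \geq C$ and $0 < \delta \leq C^{-1}$,
\begin{equation*}
|\langle \Theta, \varphi_{T,\delta} \rangle| \geq C^{-1} |\langle \nu, \varphi_{T,\delta} \rangle| - C e^{CT} \delta^{1/C}.
\end{equation*}
\end{enumerate}
\end{proposition}

For odd $n$, (i) is Melrose's Poisson formula and counting bound \cite{Mel82,Mel84}. For even $n$ it is due to Zworski \cite{Zwo98} and Vodev \cite{Vod94}, and $\mathcal{R}$ consists of the resonances in a conic neighbourhood of the real axis. Item (ii) is Ikawa's long-time estimate \cite[\S 2]{Ika90a}. See \cite[\S 1 and Appendix B]{CP} for an account in all dimensions.

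\subsection{Tame functions}

We measure the regularity of the obstacles by the nondecreasing sequences
\begin{equation*}
M_k = \max_{1 \leq i \leq J}\ \max_{1 \leq |\alpha| \leq k}\ \sup_{|\omega| = 1} |\partial^\alpha h_i(\omega)|^{1/|\alpha|}, \qquad b_k = 2 + k + M_k \qquad (k \geq 1).
\end{equation*}
A function is $s$-Gevrey if its derivatives of order $k$ are locally bounded by $C^{k+1}k!^s$. The inverse function theorem holds in this class. Applying it to the Gauss maps, we see that
\begin{equation}\label{eq:gevrey}
M_k = \mathcal{O}(k^s) \quad \textup{if } \partial D \textup{ is $s$-Gevrey}.
\end{equation}
The next definition keeps track of the $M_k$ through geometric constructions.

\begin{definition}
A smooth function $f$ on an open subset $V$ of $\R^p$ is \emph{tame} if for every compact set $V' \subseteq V$ there is an integer $N \geq 1$ such that
\begin{equation*}
\sup_{V'} |\partial^\alpha f| \leq b_{|\alpha|+N}^{N(|\alpha|+1)} \quad \textup{for all } \alpha \in \mathbb{N}^p.
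\end{equation*}
A map is tame if its components are.
\end{definition}

Tameness is a local property. Gevrey functions are tame because $b_k \geq 2+k$, and the $h_i$ are tame by homogeneity. Sums, products and derivatives of tame functions are tame. The other operations we need rest on the following count.

\begin{lemma}\label{lem:count}
Let $X_1,\dots,X_k$ be differential operators of order at most one on an open subset of $\R^p$. Let $f$ be smooth and $\beta \geq 1$. Assume that at a point $x$, for every $j \leq k$, the derivatives of order $j$ of $f$ and of the coefficients of the $X_i$ are bounded by $\beta^{j+1}$. Then
\begin{equation*}
|X_k \cdots X_1 f(x)| \leq (1+pk)^k \beta^{2k+1}.
\end{equation*}
\end{lemma}

\begin{proof}
By induction on $j \leq k$, the function $X_j \cdots X_1 f$ is a sum of at most $(1+pk)^j$ products of $j+1$ factors. Each factor is a derivative of $f$ or of a coefficient, and the orders add up to at most $j$.
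\end{proof}

\begin{lemma}\label{lem:tame}
Compositions of tame maps are tame, and so is the inverse of a tame diffeomorphism. The maps $B$ and $\tau$ are tame in analytic charts of $\mathcal{B}$.
\end{lemma}

\begin{proof}
Let $f,g$ be tame and consider $X_i = \partial_{x_i} + \sum_j \partial_i g_j(x) \partial_{y_j}$. Then $\partial^\alpha(f \circ g)(x)$ is the value at $(x,g(x))$ of $X^\alpha$ applied to $(x,y) \mapsto f(y)$. Lemma~\ref{lem:count} with $k = |\alpha|$ and $\beta = b_{k+N}^N$ shows that $f \circ g$ is tame.

If $f$ is a tame diffeomorphism, then $(Df)^{-1}$ is tame, because matrix inversion is analytic. With $X_i = \sum_j [(Df)^{-1}]_{ji} \partial_j$ we have $\partial^\alpha (f^{-1}) = (X^\alpha \mathrm{id}) \circ f^{-1}$, and Lemma~\ref{lem:count} applies again.

It follows that the implicit function theorem holds for tame maps. We apply it to the first equation in \eqref{eq:billiard}, with unknowns $(\omega',\tau)$. The relevant derivative is invertible since $D^2h_j(\omega')$ is an automorphism of $(\omega')^\perp$ and $v \cdot \omega' \neq 0$.
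\end{proof}

\subsection{Detailed results}\label{sub:results}

In the following statements, $D$ is any smooth configuration as in the introduction. We begin with the growth of $\zeta$.

\begin{theorem}\label{thm:growth}
There are entire functions $d_+$ and $d_-$, which tend to $1$ uniformly as $\re z \to +\infty$, such that $\zeta = d_+/d_-$. Moreover, there is an integer $N$ such that for every integer $A \geq 1$,
\begin{equation}\label{eq:growth}
\log|d_\pm(z)| \leq (2 + A + |z| + M_{NA})^N \quad \textup{for } \re z \geq -A.
\end{equation}
\end{theorem}

The point is that $N$ does not depend on $A$. This leads to our main result.

\begin{theorem}\label{thm:poles}
If $\eta$ is entire, then there is $c > 0$ such that $M_k \geq e^{ck}$ for all large $k$. In other words, $\eta$ has a pole whenever $\liminf_{k \to \infty} k^{-1} \log M_k = 0$.
\end{theorem}

By \cite[Theorem 1.1]{Pet24}, if $\eta$ has one pole then it has infinitely many in some vertical strip. For resonances, we sharpen Ikawa's criterion as follows.

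\begin{theorem}\label{thm:resonances}
If $\eta$ has a pole, then for every $\epsilon > 0$ there is $\alpha > 0$ such that $N_\alpha(r) \geq r^{1-\epsilon}$ for all large $r$.
\end{theorem}

Theorems~\ref{thm:resonances_simple} and~\ref{thm:zeta_simple} follow from these three results and \eqref{eq:gevrey}. To get the finiteness of the order, take $A = 1 + \lfloor |z| \rfloor$ in \eqref{eq:growth}.

Finally, number the obstacles so that $\dist(D_1,D_2) = \tau_0$, and let $e$ be the unit vector directing the shortest segment from $D_1$ to $D_2$. Let $D^a$ be obtained from $D$ by replacing $D_1$ with $D_1 + ae$. Choose $a_0 \in (0,\tau_0)$ such that $D^a$ satisfies \eqref{eq:eclipse} for $0 \leq a \leq a_0$.

\begin{theorem}\label{thm:translation}
The set of $a \in (0,a_0)$ for which the function $\eta$ of $D^a$ is entire has Hausdorff dimension zero.
\end{theorem}

\section{Reduction to an open hyperbolic map}\label{sec:reduction}

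Since $K$ is totally disconnected, a single open map in Euclidean space can describe all periodic rays without overcounting. The corrections to the symbolic coding used in \cite{Jez26} are thus not needed here.

\begin{lemma}\label{lem:model}
There are integers $p,q$, a splitting $\R^q = \R^{q_\un} \times \R^{q_\st}$, an open set $U \subseteq (0,1)^q$, a compact set $\Lambda \subseteq U$ and tame maps
\begin{equation*}
F : U \to (0,1)^q, \qquad \tau : U \to [\tau_0,+\infty), \qquad W_\pm : U \to \R^{p \times p}
\end{equation*}
with the following properties.
\begin{enumerate}[label=(\roman*)]
\item The map $F$ is a diffeomorphism onto its image, and its periodic points belong to $\Lambda$.
\item Let $G(\xi) = |\xi_\un| - |\xi_\st|$. There is $c_0 > 0$ such that
\begin{equation}\label{eq:escape}
G(DF(x)^\top \xi) \geq G(\xi) + c_0|\xi| \quad \textup{for } x \in U,\ \xi \in \R^q.
\end{equation}
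\item Let $\tau_m = \sum_{j<m} \tau \circ F^j$ and
\begin{equation*}
t_m^\pm(z) = \sum_{F^m x = x} \frac{\tr\big(W_\pm(x) W_\pm(Fx) \cdots W_\pm(F^{m-1}x)\big)}{|\det(I - DF^m(x))|} e^{-z\tau_m(x)}.
\end{equation*}
Then $|t_m^\pm(z)| \leq C^m e^{-m\tau_0 \re z}$ for $\re z \geq 0$. For $\re z \gg 1$ we have $\zeta = d_+/d_-$, where
\begin{equation}\label{eq:dpm}
d_\pm(z) = \exp\Big(-\sum_{m \geq 1} \frac{t_m^\pm(z)}{m}\Big).
\end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}
\emph{The Grassmann bundle.} Let $\mathcal{G}$ be the analytic manifold of pairs $(x,E)$, where $x \in \mathcal{B}$ and $E$ is an $(n-1)$-plane in $T_x\mathcal{B}$. Its dimension is $q = n^2-1$. Put
\begin{equation*}
\widehat{B}(x,E) = (Bx, DB(x)E), \qquad \widehat{K} = \{(x,E_\un(x)) : x \in K\}.
\end{equation*}
The set $\widehat{K}$ is invariant and homeomorphic to $K$. The vertical subbundle $\mathcal{V} \subseteq T\mathcal{G}$ has fibre $\mathrm{Hom}(E,T_x\mathcal{B}/E)$. The derivative of $\widehat{B}$ acts on it by $Y \mapsto DB \circ Y \circ (DB|_E)^{-1}$, so $\mathcal{V}$ is exponentially contracted over $\widehat{K}$. The action on $T\mathcal{G}/\mathcal{V}$ is that of $DB$, which is hyperbolic. An extension of a hyperbolic linear cocycle by another one is hyperbolic, so $\widehat{K}$ is a hyperbolic set (see also \cite[Lemma A.3]{BR75}).

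The pairs $(x,E)$ with $x \in K$ and $E \cap E_\st(x) \neq 0$ form a closed set disjoint from $\widehat{K}$. We work outside this set. If $(x,E)$ is then a periodic point, we have $x \in K$, and $E$ is an invariant complement of $E_\st(x)$. Hence $E = E_\un(x)$ and $(x,E) \in \widehat{K}$.

\emph{The weights.} Let $\mathcal{E}$ be the analytic vector bundle over $\mathcal{G}$ with fibre $\mathcal{V}_{(x,E)} \oplus (T_x\mathcal{B}/E)$, and let $S$ be the natural lift of $\widehat{B}$ to $\mathcal{E}$. Let $\mathcal{J}(x,E) > 0$ be the Jacobian of $DB(x)|_E$ for an analytic Riemannian metric on $\mathcal{B}$. Consider the bundle maps
\begin{equation*}
S_+ = -\mathcal{J}^{1/2} \bigoplus_{j \textup{ even}} \wedge^j S, \qquad S_- = -\mathcal{J}^{1/2} \bigoplus_{j \textup{ odd}} \wedge^j S.
\end{equation*}
Let $B^m x = x$ and $P = DB^m(x)$. Denote by $P_\un$ and $P_\st$ the restrictions of $P$ to $E_\un(x)$ and $E_\st(x)$, and by $P_{\mathcal{V}}$ the restriction of $D\widehat{B}^m$ to $\mathcal{V}_{(x,E_\un(x))}$. The real maps $P_\st$ and $P_{\mathcal{V}}$ have spectral radius less than one, so $\det(I-P_\st)$ and $\det(I-P_{\mathcal{V}})$ are positive. Since $P$ is symplectic, $P_\un^{-1}$ and $P_\st$ have the same eigenvalues. At the point $(x,E_\un(x))$ we therefore have
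\begin{align*}
|\det(I-P)| &= |\det P_\un| \det(I-P_\st)^2,\\
|\det(I - D\widehat{B}^m)| &= |\det(I-P)| \det(I-P_{\mathcal{V}}),\\
\tr S_+^m - \tr S_-^m &= (-1)^m |\det P_\un|^{1/2} \det(I-P_\st)\det(I-P_{\mathcal{V}}).
\end{align*}
Together these give
\begin{equation}\label{eq:sqrt}
\frac{\tr S_+^m - \tr S_-^m}{|\det(I - D\widehat{B}^m)|} = \frac{(-1)^m}{|\det(I-P)|^{1/2}}.
\end{equation}

\emph{The coordinates.} Choose a continuous inner product on $T\mathcal{G}|_{\widehat{K}}$ adapted to the dynamics. The stable and unstable spaces are orthogonal, and they are contracted by a factor $\lambda < 1$ under $D\widehat{B}$ and $D\widehat{B}^{-1}$ respectively. For $y \in \widehat{K}$, call an isometry $T_y\mathcal{G} \to \R^{q_\un} \times \R^{q_\st}$ adapted if it sends the unstable and stable spaces onto the two factors.

Let $\epsilon > 0$. Around each $y \in \widehat{K}$, take an analytic chart whose derivative at $y$ is an adapted isometry. Shrink its domain so that its image is bounded and $\mathcal{E}$ is analytically trivial over it. Shrink it further so that, at every point of $\widehat{K}$ in the domain, the derivative of the chart is an adapted isometry followed by a matrix within $\epsilon$ of $I$. As $\widehat{K}$ is compact and totally disconnected, it is covered by finitely many \emph{disjoint} open sets, each inside such a domain. We translate their images to make them disjoint and apply a common homothety. This identifies a neighbourhood of $\widehat{K}$ analytically with an open subset of $(0,1)^q$.

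Let $\Lambda$ be the image of $\widehat{K}$, and let $U$ be a small neighbourhood of $\Lambda$. Let $F$ and $\tau$ be the expressions of $\widehat{B}$ and of the flight time on $U$. Let $W_\pm$ be the transposes of the matrices of $S_\pm$ in the chosen trivializations. These maps are tame by Lemma~\ref{lem:tame}, and (i) holds.

On $\Lambda$, and hence on $U$ if it is small enough, $DF$ is within $\mathcal{O}(\epsilon)$ of a matrix $H = \mathrm{diag}(H_\un,H_\st)$ with $\|H_\un^{-1}\| \leq \lambda$ and $\|H_\st\| \leq \lambda$. For such a matrix, $G(H^\top\xi) \geq G(\xi) + (1-\lambda)|\xi|$. Since $G$ is $2$-Lipschitz, (ii) follows for small $\epsilon$.

The map $F^m$ has at most $J^m$ fixed points, and $|\det(I-DF^m)| \geq (1-\lambda)^q$ at each of them. This gives the bound in (iii). The identity $\zeta = d_+/d_-$ follows from \eqref{eq:zeta} and \eqref{eq:sqrt}.
\end{proof}

We can now state the key estimate, whose proof is postponed to \S\ref{sec:det}.

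\begin{lemma}\label{lem:key}
The functions \eqref{eq:dpm} extend to entire functions, which satisfy \eqref{eq:growth} for some $N$ and all integers $A \geq 1$.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:growth}]
Combine Lemma~\ref{lem:key} with Lemma~\ref{lem:model}(iii). The bound on $t_m^\pm$ shows that $d_\pm \to 1$ uniformly as $\re z \to +\infty$.
\end{proof}

\section{Cancellations between periodic rays}\label{sec:cancel}

Fix an integer $\sigma \geq 1$ such that $\int e^{-\sigma t} \dd|\nu|(t) < \infty$. We take it so large that, for $\re z \geq \sigma$, the exponent in \eqref{eq:zeta} has modulus at most $1$ and $|d_-(z)| \geq 1/2$.

\subsection{The case of an entire function}

If $\eta$ is entire, then the rays cancel almost perfectly. With unspecified constants depending on $A$, this follows from \cite[\S 2]{Pet25}. Theorem~\ref{thm:growth} makes the dependence on $A$ explicit, which allows us to use short rays.

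\begin{lemma}\label{lem:cancel}
Assume that $\eta$ is entire. There are $C$ and $N$ such that for all integers $A \geq 1$, all $T > 0$ and $0 < \delta \leq \min(1,T/2)$,
\begin{equation}\label{eq:cancel}
|\langle \nu, \varphi_{T,\delta} \rangle| \leq C \delta^{-N} e^{-AT/2} (2 + A + M_{NA})^N.
\end{equation}
\end{lemma}

\begin{proof}
The exponent in \eqref{eq:zeta} extends to an entire primitive $u$ of $\eta$, and $d_+ = d_- e^u$ on $\C$. Let $-A \leq \re z \leq \sigma$. We apply Lemma~\ref{lem:quotient} in the disk of centre $\sigma + i \im z$ and radius $2(A+\sigma)$. There, $d_\pm$ are bounded by Theorem~\ref{thm:growth} with $2A+\sigma$ in place of $A$. After increasing $N$, independently of $A$, we obtain
\begin{equation*}
|\eta(z)| \leq (2 + A + M_{NA})^N (1+|z|)^N \quad \textup{for } -A \leq \re z \leq \sigma.
\end{equation*}
By Fourier inversion and a shift of contour,
\begin{equation*}
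\langle \nu, \varphi_{T,\delta} \rangle = \frac{1}{2i\pi} \int_{\re z = \sigma} \eta(z) \Phi_{T,\delta}(z) \dd z = \frac{1}{2i\pi} \int_{\re z = -A} \eta(z) \Phi_{T,\delta}(z) \dd z.
\end{equation*}
We conclude using \eqref{eq:PW} with $p = N+2$ and the inequality $1+|z| \leq \delta^{-1}(1+\delta|z|)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:poles}]
Take $T = 2\tau_0$ and $\delta = \min(1,\tau_0/2)$. Every periodic ray of length less than $3\tau_0$ has exactly two reflections, so it has positive mass in $\nu$. The shortest segment between two obstacles carries a ray of length $2\tau_0$. Thus $\langle \nu, \varphi_{T,\delta} \rangle > 0$. If $\eta$ is entire, \eqref{eq:cancel} gives $c' > 0$ such that
\begin{equation*}
2 + A + M_{NA} \geq c' e^{A\tau_0/N} \quad \textup{for all integers } A \geq 1.
\end{equation*}
Since $M_k$ is nondecreasing, the result follows by taking $A = \lfloor k/N \rfloor$.
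\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:translation}]
The distance from $D_1+ae$ to $D_2$ is $\tau_0-a$. For $a > 0$, every other distance between obstacles of $D^a$ is larger. Indeed, suppose that $x \in D_1$ and $y \in D_j$, with $j \neq 1$, satisfy $|y-x-ae| \leq \tau_0-a$. Equality in the triangle inequality forces $y-x = \tau_0 e$. Then $x$ is the point of $\partial D_1$ with outer normal $e$, and so $j = 2$.

Fix a compact interval $I \subseteq (0,a_0)$. There is $c > 0$ such that, for $a \in I$, the other distances are at least $\tau_0-a+c$, and $\tau_0-a \geq c$.

By Proposition~\ref{prop:billiard}, a cyclic itinerary with $m$ reflections determines one periodic ray of $D^a$. Its length $T(a)$ is smooth in $a$ by the implicit function theorem. The ray is a critical point of the length among polygons with vertices on the prescribed boundaries. So $T'(a)$ can be computed by translating the vertices that lie on $D_1+ae$ and fixing the others. Each side contributes at most $1$ in modulus, whence $|T'(a)| \leq m$.

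Let $k \geq 1$ and $g(a) = T(a) - 2k(\tau_0-a)$. Exclude the $k$-th iterate of the ray between the first two obstacles. If $m \geq 2k$, then $g \geq c$ on $I$. If $m < 2k$, then $g' \geq 1$ on $I$.

For $\beta > 0$, let $E_{k,\beta}$ be the set of $a \in I$ such that $|g(a)| \leq e^{-\beta k}$ for one of these itineraries. For large $k$, it is covered by $J^{2k}$ intervals of length $2e^{-\beta k}$. Hence $\limsup_k E_{k,\beta}$ has Hausdorff dimension at most $2\beta^{-1}\log J$. The intersection $E$ of these sets over all $\beta > 0$ has dimension zero.

Let $a \in I \setminus E$, and choose $\beta$ such that $a \notin E_{k,\beta}$ for all large $k$. Take $T = 2k(\tau_0-a)$ and $\delta = e^{-\beta k}$. Only the excluded iterate contributes to $\langle \nu, \varphi_{T,\delta} \rangle$, which is therefore at least $e^{-Ck}$. If $\eta$ were entire, Lemma~\ref{lem:cancel} for $D^a$ would give
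\begin{equation*}
e^{-Ck} \leq C_A\, e^{(N\beta - A(\tau_0-a))k}
\end{equation*}
for every $A$ and all large $k$. This is false for large $A$. It remains to exhaust $(0,a_0)$ by countably many intervals $I$.
\end{proof}

\subsection{The case of a pole}

Ikawa \cite[Proposition 2.3]{Ika90a} showed that a singularity of $\eta$ prevents cancellation along some sequence of lengths. Using that $\eta$ is meromorphic, we find such lengths at every scale.

\begin{lemma}\label{lem:scales}
Assume that $\eta$ has a pole. There is $a \geq 1$ such that, for every large integer $k$ and every $\delta \in (0,e^{-ak}]$, some $T \in [k/a,ak]$ satisfies $|\langle \nu, \varphi_{T,\delta} \rangle| \geq e^{-ak}$.
\end{lemma}

\begin{proof}
By Theorem~\ref{thm:growth}, $\eta$ is meromorphic with simple poles. Avoiding countably many lines, choose $z_0$ with $\re z_0 \geq \sigma+1$ that has a unique nearest pole. This pole dominates the Taylor coefficients of $\eta$ at $z_0$. With $g_k(t) = t^k e^{-z_0 t}/k!$, there is thus $a_1 > 0$ such that
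\begin{equation*}
\Big| \int g_k \,\dd\nu \Big| = \frac{|\eta^{(k)}(z_0)|}{k!} \geq e^{-a_1 k} \quad \textup{for all large } k.
\end{equation*}
For $t = xk > 0$, the inequality $k! \geq (k/e)^k$ gives
\begin{equation}\label{eq:gk}
|g_k(t)| \leq (xe^{1-x})^k e^{-\sigma t} \leq e^{-\sigma t}.
\end{equation}
Since $g_k' = g_{k-1} - z_0 g_k$, we also have $|g_k'(t)| \leq Ce^{-\sigma t}$.

Set $f(T) = \langle \nu, \varphi_{T,\delta} \rangle/(\delta \int \varphi)$. Fubini's theorem gives, uniformly in $k$ and in small $\delta$,
\begin{equation*}
\int_0^\infty g_k f \,\dd T = \int g_k \,\dd\nu + \mathcal{O}(\delta), \qquad \int_0^\infty e^{-\sigma T} |f(T)| \dd T \leq C.
\end{equation*}
Choose $a_2 \geq a_1+1$ such that $xe^{1-x} \leq e^{-a_1-1}$ for $x \notin [1/a_2,a_2]$. By \eqref{eq:gk}, for large $k$ and $\delta \leq e^{-a_2k}$,
\begin{equation*}
\int_{k/a_2}^{a_2k} |f(T)| \dd T \geq \frac{1}{2} e^{-a_1k}.
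\end{equation*}
The function $f$ vanishes unless $T$ is within $\delta$ of the length of a ray. In $[k/a_2,a_2k]$, such $T$ form a set of measure at most $\delta e^{Ck}$. So $\delta|f(T)| \geq \frac12 e^{-(a_1+C)k}$ for some $T$ in this interval, which proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:resonances}]
Let $0 < \epsilon < 1/2$, and let $\theta > 0$ be small, with $a\theta \leq \epsilon$. For large $r$, put $\delta = r^{\epsilon-1}$ and $k = \lfloor \theta \log r \rfloor$. Then $\delta \leq r^{-\epsilon} \leq e^{-ak}$. Let $T$ be given by Lemma~\ref{lem:scales}. The error term in Proposition~\ref{prop:wave}(ii) is at most $Cr^{Ca\theta - 1/(2C)}$, which is $o(e^{-ak})$ if $\theta$ is small enough. Using Proposition~\ref{prop:wave}(i) as well, we get $c > 0$ such that
\begin{equation*}
c r^{-\epsilon} \leq |\langle \Theta, \varphi_{T,\delta} \rangle| \leq \sum_{\mu \in \mathcal{R}} |\Phi_{T,\delta}(i\mu)| + C\delta.
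\end{equation*}
We split the sum into three parts and use \eqref{eq:PW}.

If $|\mu| > r$, then $\delta|\mu| \geq |\mu|^\epsilon$. Taking $p$ large, these terms contribute $\mathcal{O}(r^{-1})$. The terms with $|\mu| \leq r$ and $\im\mu > \alpha$ contribute $\mathcal{O}(r^n e^{-\alpha k/(2a)})$. This is $\mathcal{O}(r^{-1})$ for $\alpha = 2a(n+1)/\theta$. Each remaining term is $\mathcal{O}(\delta)$, and there are at most $N_\alpha(r)$ of them.

Hence $cr^{-\epsilon} \leq C\delta(N_\alpha(r)+1)$, that is, $N_\alpha(r)+1 \geq (c/C) r^{1-2\epsilon}$. Since $\epsilon$ is arbitrary, the theorem follows.
\end{proof}

\section{Dynamical determinants with finitely many derivatives}\label{sec:det}

We now prove Lemma~\ref{lem:key}. We fix a sign and write $W, t_m, d$ for $W_\pm, t_m^\pm, d_\pm$. Throughout, $A \geq 1$ is an integer and $\re z \geq -A$. \emph{Constants do not depend on $A$, on $z$, or on the number $k$ of derivatives used.}

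Let $\chi$ be a Gevrey function, compactly supported in $U$ and equal to $1$ on $\Lambda$. We view $(0,1)^q$ as a subset of the torus $\mathbb{T}^q = \R^q/\Z^q$. On $L^2(\mathbb{T}^q,\C^p)$ we define
\begin{equation*}
\mathcal{L}_z f = a_z \cdot (f \circ F), \qquad a_z = \chi e^{-z\tau} W.
\end{equation*}
This is an entire family of bounded operators. There is $C_0 > 0$ such that
\begin{equation}\label{eq:L2}
\|\mathcal{L}_z\| \leq e^{C_0A} \quad \textup{and} \quad \sup_{\supp\chi} |e^{-z\tau}| \leq e^{C_0A}.
\end{equation}
In the Fourier basis, the matrix of $\mathcal{L}_z$ consists of the $p \times p$ blocks
\begin{equation}\label{eq:entries}
L_z(\xi,\xi') = \int a_z(x) e^{2i\pi(\xi' \cdot F(x) - \xi \cdot x)} \dd x, \qquad \xi,\xi' \in \Z^q.
\end{equation}
We always write $\rho = |\xi| + |\xi'|$.

We first turn $G$ into an integer-valued escape function of logarithmic size.

\begin{lemma}\label{lem:level}
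There are $\epsilon_0 > 0$ and $\ell : \Z^q \to \Z$, with $|\ell(\xi)| \leq C\log(2+|\xi|)$, such that if $\rho \neq 0$ and $\ell(\xi) \leq \ell(\xi')$, then
\begin{equation*}
|DF(x)^\top\xi' - \xi| \geq \epsilon_0\rho \quad \textup{for all } x \in \supp\chi.
\end{equation*}
\end{lemma}

\begin{proof}
Let $C'$ bound $\|DF\|$ on $\supp\chi$. Choose $\epsilon_0 \leq 1/2$ with $3\epsilon_0 \leq c_0/(2+2C')$, and put
\begin{equation*}
\ell(\xi) = \lfloor 2\epsilon_0^{-1} \arsinh G(\xi) \rfloor.
\end{equation*}
Suppose that $|DF(x)^\top\xi' - \xi| < \epsilon_0\rho$ for some $x \in \supp\chi$. Then $\rho \leq (1+C')|\xi'| + \rho/2$, so $c_0|\xi'| \geq 3\epsilon_0\rho$. By \eqref{eq:escape},
\begin{equation*}
G(\xi) \geq G(DF(x)^\top\xi') - 2\epsilon_0\rho \geq G(\xi') + \epsilon_0\rho.
\end{equation*}
Both $G(\xi)$ and $G(\xi')$ lie in $[-\rho,\rho]$. On this interval the derivative of $\arsinh$ is at least $1/(2\rho)$, because $\rho \geq 1$. Thus $\ell(\xi) \geq \ell(\xi')+1$.
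\end{proof}

The entries that do not increase $\ell$ are consequently small. This is the only estimate in this section that uses tameness.

\begin{lemma}\label{lem:phase}
There is an integer $N_0$ with the following property. Let $k \geq 1$ and $\beta_k(z) = (1+|z|) b_{k+N_0}^{N_0}$. If $\rho \neq 0$ and $\ell(\xi) \leq \ell(\xi')$, then
\begin{equation*}
\|L_z(\xi,\xi')\| \leq e^{C_0A} \big(\beta_k(z)/\rho\big)^k.
\end{equation*}
\end{lemma}

\begin{proof}
Let $\psi(x) = (\xi' \cdot F(x) - \xi \cdot x)/\rho$ and $V = \nabla\psi/|\nabla\psi|^2$. Where $\nabla\psi \neq 0$, the field $V$ is a tame function of $(x,\xi/\rho,\xi'/\rho)$. By Lemma~\ref{lem:level}, these variables stay in a fixed compact subset of that open set when $x \in \supp\chi$.

Put $X_z f = \operatorname{div}(fV) - z(V \cdot \nabla\tau) f$. After $k$ integrations by parts, \eqref{eq:entries} becomes
\begin{equation*}
L_z(\xi,\xi') = (-2i\pi\rho)^{-k} \int e^{2i\pi\rho\psi} e^{-z\tau} X_z^k(\chi W) \,\dd x.
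\end{equation*}
Lemma~\ref{lem:count} applies to the operator $(1+|z|)^{-1}X_z$ and to the entries of $\chi W$, with $\beta = b_{k+N}^N$ for an $N$ independent of $k,z,\xi,\xi'$. Therefore
\begin{equation*}
\|X_z^k(\chi W)\| \leq p\, (1+|z|)^k (1+qk)^k\, b_{k+N}^{N(2k+1)}.
\end{equation*}
This is at most $\beta_k(z)^k$ if $N_0$ is large enough. We conclude with \eqref{eq:L2}.
\end{proof}

We now conjugate by the escape function. Let $\kappa = C_0A+2$ and consider the matrix
\begin{equation}\label{eq:conjugate}
e^{-\kappa(\ell(\xi)-\ell(\xi'))} L_z(\xi,\xi').
\end{equation}
We write it as $\mathcal{T}_z + \mathcal{Q}_z$, where $\mathcal{T}_z$ keeps the entries with $\ell(\xi) > \ell(\xi')$ and $\mathcal{Q}_z$ keeps the others.

\begin{lemma}\label{lem:split}
The matrices $\mathcal{T}_z$ and $\mathcal{Q}_z$ define a bounded operator and a trace class operator on $L^2$. They are holomorphic on $\re z > -A$ for the respective norms, and $\|\mathcal{T}_z\| \leq 1/2$.

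Moreover, there is an integer $N_1$ such that, with $R = 9\beta_{N_1A}(z)^2$, we have $\log\|\mathcal{Q}_z\| \leq CA\log R$, and $\mathcal{Q}_z$ is the sum of an operator of rank at most $CR^q$ and an operator of trace norm at most $C$.
\end{lemma}

\begin{proof}
Let $\Pi_j$ be the orthogonal projection onto the frequencies with $\ell(\xi) = j$. For each $i \geq 1$, the operator $\sum_j \Pi_{j+i}\mathcal{L}_z\Pi_j$ has norm at most $\|\mathcal{L}_z\|$, by orthogonality. Hence
\begin{equation*}
\mathcal{T}_z = \sum_{i \geq 1} e^{-\kappa i} \sum_{j \in \Z} \Pi_{j+i}\mathcal{L}_z\Pi_j
\end{equation*}
is holomorphic, with norm at most $e^{C_0A}/(e^\kappa-1) \leq 1/2$.

By Lemma~\ref{lem:level}, there is an integer $C_1 \geq C_0$ such that the weight in \eqref{eq:conjugate} is at most $(2+\rho)^{C_1A}$. Take $k = 2(C_1A+2q+1)$, and choose $N_1$ such that $k \leq N_1A$ for all $A \geq 1$. For $\rho \geq 1$, Lemma~\ref{lem:phase} bounds the blocks of $\mathcal{Q}_z$ by
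\begin{equation*}
(3\rho)^{C_1A} e^{C_0A} \Big(\frac{\beta_k(z)}{\rho}\Big)^k \leq \Big(\frac{3\beta_k(z)}{\sqrt{\rho}}\Big)^k \rho^{-2q-1}.
\end{equation*}
These bounds are summable over $\Z^{2q} \setminus \{0\}$, locally uniformly in $z$. So $\mathcal{Q}_z$ is a holomorphic family of trace class operators.

The blocks with $\rho > R$ have norm at most $\rho^{-2q-1}$, and they form an operator of trace norm at most $C$. The blocks with $\rho \leq R$ form an operator of rank at most $p(2R+1)^q$. There are $\mathcal{O}(R^{2q})$ of them, each of norm at most $(2+R)^{C_1A}e^{C_0A}$. This gives the bound on $\|\mathcal{Q}_z\|$.
\end{proof}

The operator $\mathcal{T}_z$ is strictly triangular, so it does not contribute to the traces.

\begin{lemma}\label{lem:trace}
For $m \geq 1$ we have $\tr\big((\mathcal{T}_z+\mathcal{Q}_z)^m - \mathcal{T}_z^m\big) = t_m(z)$.
\end{lemma}

\begin{proof}
The operator is trace class, and we compute its trace in the Fourier basis. Since $\mathcal{T}_z$ strictly increases $\ell$, the diagonal blocks of $\mathcal{T}_z^m$ vanish. The weights in \eqref{eq:conjugate} cancel term by term in matrix products. Hence $(\mathcal{T}_z+\mathcal{Q}_z)^m$ and $\mathcal{L}_z^m$ have the same diagonal blocks. The trace is thus
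\begin{equation}\label{eq:diagonal}
\sum_{\xi \in \Z^q} \int g(x) e^{2i\pi\xi \cdot (F^m(x)-x)} \dd x, \qquad g(x) = \tr\big(a_z(x) a_z(Fx) \cdots a_z(F^{m-1}x)\big).
\end{equation}
The function $g$ is smooth and compactly supported in the domain of $F^m$.

Iterating \eqref{eq:escape} shows that $1$ is never an eigenvalue of $DF^m(x)$. So $x \mapsto F^m(x)-x$ is a local diffeomorphism, with values in $(-1,1)^q$. It pushes $g\,\dd x$ forward to a smooth density
\begin{equation*}
g_*(y) = \sum_{F^m(x)-x = y} \frac{g(x)}{|\det(I-DF^m(x))|},
\end{equation*}
compactly supported in $(-1,1)^q$. By Poisson summation, \eqref{eq:diagonal} equals $g_*(0)$. This is $t_m(z)$, because $\chi = 1$ at all periodic points.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:key}]
By Lemma~\ref{lem:split}, the Fredholm determinant
\begin{equation*}
\Delta_A(z,w) = \det\big(I - w(I-w\mathcal{T}_z)^{-1}\mathcal{Q}_z\big)
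\end{equation*}
is holomorphic for $\re z > -A$ and $|w| < 2$. With $\mathcal{S} = \mathcal{T}_z+\mathcal{Q}_z$, it is the determinant of $H(w) = (I-w\mathcal{T}_z)^{-1}(I-w\mathcal{S})$. For small $w$, the operator $H'(w)H(w)^{-1}$ is conjugate, by $I-w\mathcal{T}_z$, to
\begin{equation*}
\mathcal{T}_z(I-w\mathcal{T}_z)^{-1} - \mathcal{S}(I-w\mathcal{S})^{-1} = -\sum_{m \geq 1} w^{m-1}(\mathcal{S}^m - \mathcal{T}_z^m).
\end{equation*}
This series converges in trace norm, and its trace is $\partial_w \log \Delta_A$. By Lemma~\ref{lem:trace}, for small $w$,
\begin{equation*}
\Delta_A(z,w) = \exp\Big(-\sum_{m \geq 1} \frac{w^m}{m} t_m(z)\Big).
\end{equation*}
If $\re z \gg 1$, the series converges for $|w| < 2$ by Lemma~\ref{lem:model}(iii), and the identity extends to $w = 1$. Hence $\Delta_A(\cdot,1)$ continues $d$ to $\re z > -A$. As $A$ is arbitrary, $d$ is entire.

It remains to bound $d(z) = \det(I-Y)$, where $Y = (I-\mathcal{T}_z)^{-1}\mathcal{Q}_z$. By Lemma~\ref{lem:split}, $Y = Y_0+Y_1$, where $Y_0$ has rank $j_0 \leq CR^q$ and $\|Y_1\|_{\tr} \leq C$. The singular values satisfy $s_{j_0+j}(Y) \leq s_j(Y_1)$. Weyl's inequality then gives
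\begin{equation*}
\log|d(z)| \leq \sum_{j \geq 1} \log(1+s_j(Y)) \leq j_0\log(1+2\|\mathcal{Q}_z\|) + \|Y_1\|_{\tr} \leq CAR^{q+1}.
\end{equation*}
Recall that $R = 9(1+|z|)^2\, b_{N_1A+N_0}^{2N_0}$ and $b_k = 2+k+M_k$. The right-hand side is therefore at most $(2+A+|z|+M_{NA})^N$, for some $N$ independent of $A$ and $z$. This proves \eqref{eq:growth} for $\re z > -A$, and for $\re z = -A$ by continuity.
\end{proof}

\appendix

\section{Quotients without zeros}\label{app}

The following variant of the Borel--Carath\'eodory inequality is standard. We give the proof because the uniformity of the constant matters.

\begin{lemma}\label{lem:quotient}
Let $f,g,u$ be holomorphic near the disk $|z-z_0| \leq r$, with $f = ge^u$. Assume that $|g(z_0)| \geq 1/2$ and $|u(z_0)| \leq 1$. Assume also that $\log|f| \leq H$ and $\log|g| \leq H$ on the disk, with $H \geq 1$. Then $|u'(z)| \leq 56H/r$ for $|z-z_0| \leq r/2$.
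\end{lemma}

\begin{proof}
Denote by $\langle \cdot \rangle$ the mean over the circle $|z-z_0| = r$. By subharmonicity, $\langle \log|g| \rangle \geq -\log 2$, and so $\langle \log^-|g| \rangle \leq H+1$. Since $\re u = \log|f| - \log|g|$, we get $\langle (\re u)^+ \rangle \leq 2H+1$. By the mean value property,
\begin{equation*}
\langle |\re u| \rangle = 2\langle (\re u)^+ \rangle - \re u(z_0) \leq 7H.
\end{equation*}
Differentiating the Schwarz formula gives
\begin{equation*}
u'(z) = \frac{1}{2\pi} \int_0^{2\pi} \frac{2re^{i\theta}}{(z_0+re^{i\theta}-z)^2} \re u(z_0+re^{i\theta}) \,\dd\theta.
\end{equation*}
For $|z-z_0| \leq r/2$, the kernel has modulus at most $8/r$.
\end{proof}

\end{document}
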